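\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}
\newtheorem{maintheorem}{Main Theorem}

\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\bench}{\mathrm{BENCH}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tv}{\tilde v}

\title{Multidimensional Budget-Feasible Mechanisms\\ for Subadditive Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Budget-feasible mechanisms are a basic tool for buying from strategic sellers. Most of their theory assumes that every seller owns a single item. In this paper we study the multidimensional model of Neogi, Pashkovich, and Swamy, in which every seller owns many items and has a private cost for each bundle of them. The benchmark in this model is the optimum after one seller has been removed. Constant-factor approximations were known for XOS valuations, but only logarithmic ones for subadditive valuations.

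We close this gap. Our first result is a constant-factor approximation for subadditive valuations and additive costs that runs in polynomial time with value and demand oracles. It is truthful in expectation, and it is individually rational and within budget on every run. It builds on subset stability and doubling, two tools from multi-agent contract design. Our second result, without computational constraints, is a universally truthful $32$-approximation for arbitrary costs. It tosses a single fair coin, and we show that no deterministic mechanism has a constant ratio. We also compare against the unrestricted optimum. If every item is affordable on its own and a seller owns at most $d$ items, the best possible ratio is $\ln d+O(1)$.
\end{abstract}

\section{Introduction}

A basic problem in mechanism design is to buy valuable goods or services with a fixed amount of money, from sellers whose costs are private~\cite{Singer10}. Often a seller has many things to offer. A data provider holds many data sets, and a contractor can take on many tasks. The buyer must then decide whom to buy from and also what to buy from each of them. A seller can try to influence both decisions through his report.

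\paragraph{Model.}
We use the model of Neogi, Pashkovich, and Swamy~\cite{NPS25}. A buyer with budget $B$ faces $n$ sellers. Seller $i$ owns a set $G_i$ of items and has a private cost $c_i(S_i)$ for each bundle $S_i\subseteq G_i$. The buyer has a public valuation $v$ over sets of items. We look for a truthful mechanism that covers the sellers' costs, pays at most $B$ in total, and buys a set of high value.

The first best, $\opt$, is the highest value of a set whose cost is at most $B$. No mechanism is within a constant factor of $\opt$, because a seller with many items can act as a monopolist~\cite{CC14,NPS25}. The benchmark proposed in~\cite{NPS25}, which we denote by $\bench$, is the optimum that remains when the most important seller is removed. For subadditive $v$, the two differ by at most the value that one seller can supply on his own.

\paragraph{Related previous work.}
For sellers with a single item, constant-factor mechanisms were found first for submodular valuations~\cite{Singer10} and then for XOS valuations~\cite{BCGL12}. For subadditive valuations, the ratio achievable in polynomial time fell from $O(\log^2 n)$~\cite{DPS11} to $O(\log n/\log\log n)$~\cite{BCGL12}, then to $O(\log\log n)$~\cite{NPS25b}, and recently to a constant~\cite{ABL26b}.

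Less is known for sellers with many items. Neogi et al.~\cite{NPS25} obtain a constant fraction of $\bench$ for XOS valuations, which gives a logarithmic ratio for subadditive ones. To our knowledge, it has remained open whether subadditive valuations admit a constant ratio, even with additive costs and unlimited computation.

\paragraph{Challenges in the multidimensional problem.}
With one item per seller, it suffices to find a monotone allocation rule. Such rules can be built in stages. For instance, one can select a candidate set by a demand query and then offer prices to its members. With several items per seller this fails, because a seller can steer which of his items become candidates.

The standard multidimensional tool is to maximize $\alpha v(S)-c(S)$ for some rate $\alpha$ and use VCG payments. For XOS valuations these payments add up to at most $\alpha v(S)$, so the rate controls the spending. For subadditive valuations it does not.

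\begin{example}[Payments can far exceed the value]\label{ex:vcg}
Each of $n\ge2$ sellers owns one item, at cost zero. The set of all items has value $2$, and every other nonempty set has value $1$. This valuation is subadditive. At rate $\alpha$ all items are bought and every seller is paid $\alpha$. The total payment is $n\alpha$, although $\alpha v(S)=2\alpha$.
\end{example}

\subsection{Our Results}

\paragraph{Constant-factor approximation.}
Our first main result is an efficient mechanism. Here each item has its own private cost, and the cost of a bundle is the sum of these.

\begin{maintheorem}[See Sections~\ref{sec:small} and~\ref{sec:together}]\label{main:poly}
For subadditive valuations and additive costs, there is a mechanism that is truthful in expectation, runs in polynomial time with value and demand queries, and obtains expected value at least $\bench/720$. On every run it covers every seller's cost and pays at most $B$.
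\end{maintheorem}

We have not optimized the constant. The payments include a random bonus, which a seller may receive on a run in which he happens to sell nothing.

\paragraph{Universal truthfulness.}
Our second main result drops the computational requirement. In return it allows arbitrary costs, it is truthful for every outcome of its randomness, and it pays only sellers who sell.

\begin{maintheorem}[See Section~\ref{sec:universal}]\label{main:universal}
For subadditive valuations and arbitrary costs, there are two deterministic, truthful, individually rational and budget-feasible mechanisms whose values add up to at least $\bench/16$. Choosing between them by a fair coin gives a universally truthful $32$-approximation. No deterministic mechanism has a ratio below $n-1$, even for additive valuations and additive costs.
\end{maintheorem}

Each of the two theorems settles the approximability of subadditive valuations up to a constant factor. We do not know whether one mechanism can be both universally truthful and efficient, as is possible for sellers with a single item~\cite{ABL26b}.

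\paragraph{Second best vs.\ first best.}
Our last result determines the loss against $\opt$ itself, up to an additive constant. Let $d=\max_i|G_i|$.

\begin{maintheorem}[See Section~\ref{sec:first-best}]\label{main:first}
Suppose that $v$ is subadditive and that every single item costs at most $B$.
\begin{itemize}
\item For arbitrary costs, a universally truthful mechanism obtains $\opt/(33+\ln d)$. No mechanism that is truthful in expectation has a ratio below $\ln d$.
\item For additive costs, a ratio of $O(1+\log d)$ is achievable in polynomial time, with the same properties as in Main Theorem~\ref{main:poly}.
\end{itemize}
\end{maintheorem}

The lower bound is the argument of Chan and Chen~\cite{CC14}, which we include for completeness. Our contribution is the upper bounds.

\subsection{Our Techniques}

\paragraph{Techniques for Main Theorem~\ref{main:poly}.}
Our starting point is the approach of D\"utting, Ezra, Feldman, and Kesselheim~\cite{DEFK25} to contracts for teams of agents with combinatorial actions. A linear contract defines a potential function, here $\alpha v(S)-c(S)$, which a demand query maximizes. They do not try to make a particular good set an equilibrium. They only require that nobody wants to drop actions, a property they call \emph{subset stability}, and then double the contract to secure a constant fraction of the value. Large agents are treated separately.

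We carry this plan over to private costs. The optimal set breaks even at the rate that spreads the budget over its value. At twice that rate the maximum potential is large, which is our Doubling Lemma. It is closest in form to the version for potential maximizers in~\cite{DEFK25b}. We cap the quantity bought through a linear constraint on lotteries, so that demand queries still optimize exactly. Subset stability then shows that the sets in an optimal lottery contain no expensive item. This lets us cut them into affordable pieces without changing any seller's incentives.

It remains to control the payments in Example~\ref{ex:vcg}. We admit only a random prefix of the sellers, which loses half of the potential. We then replace each seller's VCG utility by an unbiased estimate of it, namely his weighted marginal contribution along the random order. These estimates telescope. Their sum is therefore bounded on every run, and no averages need to be computed.

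\paragraph{Techniques for Main Theorem~\ref{main:universal}.}
We again maximize a potential, bound payments by considering only the removal of a seller, and treat large sellers separately. Now a seller earns a third of the budget for doubling a smoothed version of the buyer's value. The logarithmic potential and the use of smoothing follow the work of Anagnostides et al.~\cite{ABL26a,ABL26b}.

The new difficulty is that a seller with many items may be arbitrarily important, so that his payment is unbounded. We use the fact that sellers own disjoint items, so their menus need not come from one common optimization problem. Each seller is shown capped prices from a market that omits the largest of the \emph{other} sellers. All sellers but one then see the same market, and the remaining seller costs at most the cap. Whenever the cap binds for one of the others, a second-price rule is already a good approximation.

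\paragraph{Techniques for Main Theorem~\ref{main:first}.}
The difference between $\opt$ and $\bench$ is due to one seller. The value that he can supply is known up to a factor of $d$, so a random threshold recovers a $1/(1+\ln d)$ fraction of it.

\subsection{Related Work}

\paragraph{Budget feasibility.}
Chan and Chen~\cite{CC14} study sellers who have many identical units and one private cost per unit. Compensation design~\cite{ABL26a} replaces truthful mechanisms by payment rules that are judged by their equilibria. For agents with combinatorial actions and submodular values, that paper obtains a price of anarchy logarithmic in the number of actions. The follow-up~\cite{ABL26b} approximates subadditive functions by self-bounding ones and derives truthful mechanisms for sellers with one item. Lemma~\ref{lem:smooth} below is a version of this smoothing step. Estimating the optimum from a random sample of sellers is standard~\cite{BCGL12,NPS25}.

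\paragraph{Combinatorial contracts.}
In multi-agent contracts, costs are known and actions are hidden. Submodular rewards admit constant-factor approximations~\cite{DEFK23,DEFK25}, whereas the best ratio for subadditive rewards is $\Theta(\sqrt n)$~\cite{DEFK23,EFMS26}. Our results show that subadditivity is no such barrier when costs are hidden and deliveries are observed.

\paragraph{Combinatorial optimization.}
Linear programs over lotteries with a budget constraint were solved with demand queries in~\cite{BDO12}. Applying VCG to lotteries goes back to~\cite{LS11}. Marginal contributions along a random order underlie the Shapley value and its potential~\cite{HM89}.

\section{Model}\label{sec:model}

\paragraph{Buyer and sellers.}
The sellers own disjoint finite sets $G_1,\dots,G_n$ with union $G$. For $S\subseteq G$ and $X\subseteq[n]$ we write $S_i=S\cap G_i$, $S_X=\bigcup_{i\in X}S_i$, and $S_{-i}=S\setminus G_i$. The valuation $v:2^G\to\mathbb R_{\ge0}$ is monotone and satisfies $v(\emptyset)=0$. It is \emph{subadditive}, meaning that $v(S\cup T)\le v(S)+v(T)$.

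Seller $i$ has a cost function $c_i:2^{G_i}\to\mathbb R_{\ge0}$ with $c_i(\emptyset)=0$, and $c(S)=\sum_ic_i(S_i)$. Costs are \emph{additive} if $c(S)=\sum_{e\in S}c_e$. A \emph{lottery} $q$ is a distribution over sets of items. We write $v(q)$, $c(q)$ and $c_i(q)$ for the expectations under $q$.

\paragraph{Mechanisms and utilities.}
A mechanism receives reported costs, buys a set $S$, and pays $p_i\ge0$ to seller $i$. His utility is $p_i-c_i(S_i)$. We call a mechanism \emph{feasible} if, for all reports and all outcomes of its randomness, $p_i$ is at least the reported cost of $S_i$ and $\sum_ip_i\le B$. It is \emph{truthful in expectation} if the true report maximizes a seller's expected utility, whatever the others report. It is \emph{universally truthful} if this holds for every outcome of its randomness.

A \emph{menu} for seller $i$ is a list of priced bundles that includes $\emptyset$ at price zero.

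\begin{observation}\label{obs:menu}
Suppose that each seller's menu depends only on the reports of the others, and that he is assigned an entry that maximizes price minus reported cost. Then the mechanism is truthful and covers all costs, however ties are broken.
\end{observation}

\paragraph{The benchmarks.}
For $X\subseteq[n]$ let $\opt(X)=\max\{v(S): S\subseteq G_X,\ c(S)\le B\}$. We set
\[
\opt=\opt([n]),\qquad \bench=\min_{i}\opt([n]\setminus\{i\}),\qquad u_i=\opt(\{i\}).
\]
By subadditivity,
\begin{equation}\label{eq:opt-bench}
\opt\le\bench+\max_iu_i .
\end{equation}

\paragraph{Value and demand oracles.}
A value query returns $v(S)$. A demand query takes nonnegative item prices and returns a set that maximizes value minus price. In statements about running time, all numbers are rational and of polynomial length.

\paragraph{Random prefixes.}
Let $X$ be a set of $h$ sellers. Order $X$ uniformly at random, and independently choose $k$ uniformly from $\{0,\dots,h\}$. The set $A$ of the first $k$ sellers is a \emph{random prefix} of $X$. The sets $A$ and $X\setminus A$ have the same distribution. Let $\pi_i$ be the position of seller $i$, and let $A_i$ consist of the first $\pi_i$ sellers.

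\begin{lemma}\label{lem:prefix}
Let $g$ be a monotone function on subsets of $X$ with $g(\emptyset)=0$, and let
\[
\Delta_i=\frac{\pi_i}{h+1}\bigl(g(A_i)-g(A_i\setminus\{i\})\bigr)\ge0 .
\]
\begin{enumerate}
\item[(a)] $\E[\Delta_i]=\E[g(A)-g(A\setminus\{i\})]$ for every $i\in X$.
\item[(b)] $\sum_i\Delta_i\le g(X)$ for every order, and $\E[\sum_i\Delta_i]=g(X)-\E[g(A)]$.
\item[(c)] If $g$ is subadditive, then $\E[g(A)]\ge g(X)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a set $Y\ni i$ of size $k$ we have
\[
\Pr[A=Y]=\frac1{(h+1)\binom hk}\qquad\text{and}\qquad \Pr[A_i=Y]=\frac{(k-1)!\,(h-k)!}{h!}=\frac1{k\binom hk}.
\]
Thus $\Pr[A=Y]=\frac k{h+1}\Pr[A_i=Y]$, which gives (a). Next, let $g_k$ be the value of $g$ on the first $k$ sellers. Then
\[
\sum_i\Delta_i=\sum_{k=1}^h\frac k{h+1}(g_k-g_{k-1})=g(X)-\frac1{h+1}\sum_{k=0}^hg_k ,
\]
which gives (b). For (c), take expectations in $g(A)+g(X\setminus A)\ge g(X)$.
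\end{proof}

\section{A Constant-Factor Approximation When No Item Is Large}\label{sec:small}

In this section and the next, costs are additive. Our first ingredient for Main Theorem~\ref{main:poly} is a mechanism for a given set $X$ of sellers and a given target value $V>0$. Let
\[
\tau=\frac V5,\qquad \alpha=\frac{2B}V,\qquad b=\alpha\tau=\frac{2B}5 .
\]
An item $e$ is \emph{small} if $v(\{e\})\le\tau$, and \emph{large} otherwise. This does not depend on the reports.

\begin{theorem}\label{thm:small}
Algorithm~\ref{alg:small} is feasible, is truthful in expectation, and runs in polynomial time with value and demand queries. If some lottery $q$ over sets of small items in $G_X$ has $v(q)\ge V$ and $c(q)\le B$, then its expected value is at least $V/40$.
\end{theorem}

\paragraph{Proof outline.}
In Section~\ref{sec:doubling} we define a capped potential. We show that its maximizers are subset stable and that its maximum is large. In Section~\ref{sec:rounding} we use subset stability to replace a maximizer by a lottery over cheap sets. In Section~\ref{sec:payments} we add the payments and prove the theorem.

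\subsection{Subset Stability and the Doubling Lemma}\label{sec:doubling}

For $Y\subseteq X$, define
\begin{equation}\label{eq:W}
W(Y)=\max\bigl\{\alpha v(q)-c(q)\;:\; q\text{ is a lottery over sets of small items in }G_Y,\ v(q)\le\tau\bigr\}.
\end{equation}
The feasible region does not depend on the costs.

\begin{lemma}\label{lem:W}
The function $W$ is monotone and subadditive, with $W(\emptyset)=0$ and $0\le W\le b$. An optimal lottery with polynomial support can be computed in polynomial time with value and demand queries.
\end{lemma}

\begin{proof}
Monotonicity and the bounds are immediate. For subadditivity it suffices to consider disjoint $Y$ and $Z$. Take an optimal lottery for $Y\cup Z$, and intersect its sets with $G_Y$ and with $G_Z$. Both resulting lotteries are feasible, since $v$ is monotone. Their costs add up to the original cost, and their values add up to at least the original value.

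Program~\eqref{eq:W} is linear. The empty set absorbs any unused probability, so its dual is
\[
\min\ \tau\lambda+\mu\quad\text{subject to}\quad \lambda,\mu\ge0\quad\text{and}\quad\mu\ge(\alpha-\lambda)v(S)-c(S)\ \text{ for all permitted sets }S.
\]
For $\lambda\ge\alpha$ the last constraints hold trivially. For $\lambda<\alpha$ a demand query finds the most violated one, using prices $c_e/(\alpha-\lambda)$ for permitted items and $v(G)+1$ for all others. The ellipsoid method therefore solves the dual in polynomial time. Solving the primal over the sets that it generates gives an optimal lottery~\cite{GLS88}.
\end{proof}

\begin{lemma}[Subset stability]\label{lem:stable}
Let $S$ be in the support of an optimal lottery for~\eqref{eq:W}. Then $\alpha v(S)-c(S)\ge\alpha v(S')-c(S')$ for all $S'\subseteq S$. In particular, $c_e\le b$ for all $e\in S$.
\end{lemma}

\begin{proof}
Replacing $S$ by a subset keeps the lottery feasible, so it cannot increase the objective. Taking $S'=S\setminus\{e\}$ gives
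\[
c_e\le\alpha\bigl(v(S)-v(S\setminus\{e\})\bigr)\le\alpha v(\{e\})\le\alpha\tau=b. \qedhere
\]
\end{proof}

\begin{lemma}[The Doubling Lemma]\label{lem:doubling}
Suppose that a lottery $q$ over sets of small items in $G_X$ has $v(q)\ge\tau$ and breaks even at rate $\alpha/2$, that is, $c(q)\le\frac\alpha2v(q)$. Then a random prefix $A$ of $X$ satisfies $\E[W(A)]\ge b/4$.
\end{lemma}

\begin{proof}
Use $q$ with probability $\tau/v(q)$, and the empty set otherwise. This lottery has value $\tau$ and cost at most $\alpha\tau/2$. Hence $W(X)\ge b/2$. Now apply Lemmas~\ref{lem:W} and~\ref{lem:prefix}(c).
\end{proof}

\subsection{From Lotteries to Affordable Sets}\label{sec:rounding}

An optimal lottery is cheap on average, but some of its sets may cost far more than $B$. The next lemma removes this problem while scaling every item's probability by the same factor.

\begin{lemma}\label{lem:rounding}
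From an optimal lottery $q$ for~\eqref{eq:W}, one can compute in polynomial time a lottery $q'$ such that:
\begin{enumerate}
\item[(a)] every set in the support of $q'$ costs at most $2b$;
\item[(b)] every item is chosen under $q'$ with exactly half its probability under $q$;
\item[(c)] $v(q')\ge v(q)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut each set $S$ in the support of $q$ into pieces. Add its items one at a time to the current piece, and start a new piece as soon as the cost exceeds $b$. By Lemma~\ref{lem:stable}, every piece costs at most $2b$. All pieces but the last cost more than $b$, so there are at most $1+c(S)/b$ of them.

Give each piece of $S$ probability $q_S/2$. The objective value of $q$ is nonnegative, so $c(q)\le\alpha v(q)\le b$. The total probability is therefore at most $\frac12(1+c(q)/b)\le1$. Put the remainder on $\emptyset$. Properties (a) and (b) hold by construction, and (c) follows from subadditivity.
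\end{proof}

\subsection{Paying Along a Random Order}\label{sec:payments}

\begin{algorithm}[ht]
\caption{Buying small items from $X$ with target $V$}\label{alg:small}
\begin{algorithmic}[1]
\State Draw a random order of $X$ and a random prefix $A$
\State Compute an optimal lottery $q^A$ for $W(A)$, using the reported costs
\State Apply Lemma~\ref{lem:rounding} to $q^A$, draw a set $T$ from the result, and buy $T$
\For{$i\in X$}
\State Let $\Delta_i=\frac{\pi_i}{|X|+1}\bigl(W(A_i)-W(A_i\setminus\{i\})\bigr)$
\State Pay seller $i$ the reported cost of $T_i$ plus a bonus of $\Delta_i/2$
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
The algorithm solves $O(n)$ programs of the form~\eqref{eq:W}, so it runs in polynomial time by Lemma~\ref{lem:W}.

\emph{Feasibility.} Bonuses are nonnegative, so costs are covered. By Lemma~\ref{lem:rounding}(a), the reimbursements total at most $2b$. By Lemma~\ref{lem:prefix}(b), the bonuses total at most $W(X)/2\le b/2$. Together this is at most $5b/2=B$.

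\emph{Truthfulness.} Fix the reports of the other sellers. Let seller $i$ have cost $c_i$ and report $\hat c_i$. Let $\hat W$ and $\hat q^A$ be computed from this report, and let $W$ and $c$ refer to his true cost. Since costs are additive, Lemmas~\ref{lem:rounding}(b) and~\ref{lem:prefix}(a) show that his expected utility is
\[
\tfrac12\,\E\bigl[\hat c_i(\hat q^A)-c_i(\hat q^A)+\hat W(A)-\hat W(A\setminus\{i\})\bigr]
=\tfrac12\,\E\bigl[\alpha v(\hat q^A)-c(\hat q^A)-W(A\setminus\{i\})\bigr].
\]
Here we used that $\hat W(A\setminus\{i\})$ does not depend on his report. The lottery $\hat q^A$ is feasible for~\eqref{eq:W}, so $\alpha v(\hat q^A)-c(\hat q^A)\le W(A)$. Equality holds for every $A$ when $\hat c_i=c_i$. Hence the true report is optimal.

\emph{Value.} The lottery $q$ in the statement has $c(q)\le B=\frac\alpha2V\le\frac\alpha2v(q)$, so the Doubling Lemma applies. Since $\alpha v(q^A)\ge W(A)$, Lemma~\ref{lem:rounding}(c) gives
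\[
\E[v(T)]\ge\frac{\E[W(A)]}{2\alpha}\ge\frac b{8\alpha}=\frac\tau8=\frac V{40}. \qedhere
\]
\end{proof}

\section{Putting it all Together}\label{sec:together}

In this section we finish the proof of Main Theorem~\ref{main:poly}. We still have to deal with large items and to find a suitable target. Define
\[
L(X)=\max\bigl\{v(q): q\text{ is a lottery over subsets of }\{e\in G_X:c_e\le B\},\ c(q)\le B\bigr\}.
\]
Clearly $L(X)\ge\opt(X)$. The function $L$ is monotone and subadditive, by the restriction argument in Lemma~\ref{lem:W}. It is also computable in polynomial time, because the dual constraints $\mu\ge v(S)-\lambda c(S)$ are separated by a demand query (see also~\cite{BDO12}).

\begin{proposition}\label{prop:extract}
For every $X$ and $V>0$ there is a feasible polynomial-time mechanism $\textsc{Extract}(X,V)$ that is truthful in expectation. It obtains expected value at least $V/45$ whenever $L(X)\ge V$.
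\end{proposition}

\begin{proof}
With probability $8/9$, run Algorithm~\ref{alg:small}. Otherwise approach the sellers of $X$ in index order, and offer $B$ for one large item of the seller's choice. The first seller who has a large item of cost at most $B$ sells his cheapest large item, and the process stops. This branch is feasible and truthful by Observation~\ref{obs:menu}.

Suppose $L(X)\ge V$. If some large item in $G_X$ costs at most $B$, the second branch contributes at least $\tau/9=V/45$. If not, the lottery attaining $L(X)$ uses only small items. By Theorem~\ref{thm:small}, the first branch then contributes at least $\frac89\cdot\frac V{40}=V/45$.
\end{proof}

The following is a form of the usual sampling argument.

\begin{lemma}\label{lem:sample}
Let $\beta=\min_iL([n]\setminus\{i\})$. Place each seller in $X_1$ or $X_2$ independently and uniformly at random. With probability at least $1/4$, we have $L(X_2)\ge L(X_1)\ge\beta/4$.
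\end{lemma}

\begin{proof}
The case $\beta=0$ follows from symmetry, so assume $\beta>0$. Let $Y$ be an inclusion-minimal set with $L(Y)\ge\beta/2$. Pick $i\in Y$ and let $Z=[n]\setminus Y$. Then $\beta\le L(Y\setminus\{i\})+L(Z)$, so $L(Z)\ge\beta/2$ by the minimality of $Y$.

Condition on the two unordered splits of $Y$ and of $Z$. By subadditivity, each split has a part whose $L$-value is at least $\beta/4$. The sides on which these two parts land are independent and uniform. With probability $1/2$ the sides differ, and then $\min\{L(X_1),L(X_2)\}\ge\beta/4$. The claim follows by the symmetry between $X_1$ and $X_2$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main:poly}]
Draw $X_1$ and $X_2$ as in Lemma~\ref{lem:sample}, and let $V=L(X_1)$. If $V=0$, buy nothing. Otherwise run $\textsc{Extract}(X_2,V)$. Sellers in $X_1$ neither sell nor are paid, and sellers in $X_2$ cannot influence $V$. So the mechanism inherits feasibility, truthfulness and efficiency from Proposition~\ref{prop:extract}. Its expected value is at least $\frac14\cdot\frac\beta4\cdot\frac1{45}\ge\bench/720$.
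\end{proof}

\section{Universal Truthfulness with a Single Coin}\label{sec:universal}

In this section we prove Main Theorem~\ref{main:universal}. Costs are now arbitrary. We assume $n\ge2$, since otherwise $\bench=0$ and we may buy nothing.

Rank the sellers by decreasing $u_i$, computed from the reports, and break ties in favor of smaller indices. Let $i^\star$ be the first seller, and let $u^{(2)}=\max_{i\ne i^\star}u_i$. For each seller $j$, let $a(j)$ be the first among the sellers other than $j$. Then $a(j)$ does not depend on the report of $j$, and $a(j)=i^\star$ for all $j\neq i^\star$.

\subsection{Approximating the Single Seller Benchmark}

The first mechanism is a second-price rule, in the spirit of the treatment of large sellers in~\cite{NPS25}.

\begin{lemma}\label{lem:second}
There is a deterministic, truthful and feasible mechanism $M_1$ with value at least $u^{(2)}$.
\end{lemma}

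\begin{proof}
Offer seller $j$ the price $B$ for every nonempty $T\subseteq G_j$ such that $v(T)>u_{a(j)}$, or such that $v(T)=u_{a(j)}$ and $j<a(j)$. Break ties in favor of selling. Observation~\ref{obs:menu} gives truthfulness.

For $j\ne i^\star$, every such bundle costs more than $B$, since otherwise $j$ would be ranked ahead of $i^\star$. So only $i^\star$ can be paid. If $u^{(2)}>0$, a bundle attaining $u_{i^\star}$ is on his menu and costs at most $B$. He therefore sells some bundle of value at least $u^{(2)}$.
\end{proof}

\subsection{Paying Sellers to Double the Value}

Let $A$ be a random prefix of $[n]$, and define the smoothed valuation $\tv(S)=\E[v(S_A)]$.

\begin{lemma}[See also~\cite{ABL26b}]\label{lem:smooth}
The function $\tv$ is monotone. For all $S$ and $j$,
\[
\frac{v(S)}2\le\tv(S)\le v(S),\qquad \tv(S)-\tv(S_{-j})\le\frac{v(S_j)}2,\qquad\sum_i\bigl(\tv(S)-\tv(S_{-i})\bigr)\le\tv(S).
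\]
\end{lemma}

\begin{proof}
Monotonicity and $\tv\le v$ follow from the monotonicity of $v$. Apply Lemma~\ref{lem:prefix} to $g(Y)=v(S_Y)$. Part (c) gives $\tv(S)\ge v(S)/2$. Parts (a) and (b) show that the sum in the statement equals $v(S)-\tv(S)$, which is at most $\tv(S)$. The middle inequality follows from subadditivity and $\Pr[j\in A]=1/2$.
\end{proof}

Let $\kappa=B/3$. Call a set $S$ \emph{cheap} if $c_i(S_i)\le\kappa$ for all $i$. Our potential is
\[
\Gamma(S)=\tv(S)\,2^{-c(S)/\kappa}.
\]
For a seller $j$ and a bundle $T\subseteq G_j$, define
\begin{align*}
\Gamma_j(T)&=\max\bigl\{\tv(T\cup R)\,2^{-c(R)/\kappa}:\ R\text{ is cheap and }R_j=R_{a(j)}=\emptyset\bigr\},\\
p_j(T)&=\kappa\cdot\min\Bigl\{1,\ \log_2\frac{\Gamma_j(T)}{\Gamma_j(\emptyset)}\Bigr\}.
\end{align*}
We read $0/0$ as $1$, and $x/0$ as $\infty$ for $x>0$. Then $0\le p_j(T)\le\kappa$ and $p_j(\emptyset)=0$. These prices do not depend on the report of $j$.

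\begin{algorithm}[ht]
\caption{The mechanism $M_2$}\label{alg:doubling}
\begin{algorithmic}[1]
\State Let $S$ maximize $\Gamma$ among cheap sets with $S_{i^\star}=\emptyset$, taking $S=\emptyset$ if the maximum is $0$
\For{$j\in[n]$}
\State Let $T_j\subseteq G_j$ maximize $p_j(T_j)-c_j(T_j)$, taking $T_j=S_j$ if $S_j$ is a maximizer
\State Buy $T_j$ and pay $p_j(T_j)$
\EndFor
\end{algorithmic}
\end{algorithm}

By Observation~\ref{obs:menu}, $M_2$ is truthful and covers all costs. From now on $S$ is the set chosen in its first line. If $\Gamma(S)>0$, let $x_j=1-\tv(S_{-j})/\tv(S)$. By Lemma~\ref{lem:smooth}, $x_j\ge0$ and $\sum_jx_j\le1$.

\begin{lemma}\label{lem:consistent}
Suppose that $\Gamma(S)>0$, $j\ne i^\star$, and $x_j\le1/2$. Then $T_j=S_j$ and $p_j(S_j)\le2\kappa x_j$.
\end{lemma}

\begin{proof}
Since $a(j)=i^\star$, the choice of $S$ gives
\begin{equation}\label{eq:potential}
\Gamma_j(T)\,2^{-c_j(T)/\kappa}\le\Gamma(S)\qquad\text{whenever }c_j(T)\le\kappa .
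\end{equation}
Taking $R=S_{-j}$ shows that equality holds for $T=S_j$. The same $R$ gives
\[
\Gamma_j(\emptyset)\ge\tv(S_{-j})\,2^{-c(S_{-j})/\kappa}=(1-x_j)\,\Gamma_j(S_j)>0 .
\]
Hence $\Gamma_j(S_j)/\Gamma_j(\emptyset)\le2$, so the cap does not affect the price of $S_j$. Moreover,
\[
p_j(S_j)\le\kappa\log_2\frac1{1-x_j}\le2\kappa x_j ,
\]
where the last step uses the convexity of $x\mapsto\log_2\frac1{1-x}$ on $[0,1/2]$.

For every $T$ with $c_j(T)\le\kappa$, including $T=\emptyset$, Inequality~\eqref{eq:potential} gives
\[
p_j(T)-c_j(T)\le\kappa\log_2\frac{\Gamma(S)}{\Gamma_j(\emptyset)}=p_j(S_j)-c_j(S_j).
\]
Every other bundle has negative utility, because prices are at most $\kappa$. Thus $S_j$ is a maximizer.
\end{proof}

\begin{lemma}\label{lem:budget}
The mechanism $M_2$ pays at most $B$.
\end{lemma}

\begin{proof}
Seller $i^\star$ is paid at most $\kappa$. Consider a seller $j\neq i^\star$. If $\Gamma(S)=0$, then \eqref{eq:potential} still holds, and shows that each of his bundles of cost at most $\kappa$ has price zero. He is then paid nothing.

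If $\Gamma(S)>0$, he is paid at most $2\kappa x_j$. For $x_j\le1/2$ this is Lemma~\ref{lem:consistent}, and for $x_j>1/2$ it follows from the cap. The total is at most $\kappa+2\kappa\sum_jx_j\le3\kappa=B$.
\end{proof}

\begin{lemma}\label{lem:value}
It holds that $\bench\le16\max\{\tv(S),u^{(2)}\}$.
\end{lemma}

\begin{proof}
Let $O$ attain $\opt([n]\setminus\{i^\star\})$, so that $v(O)\ge\bench$. Let $r$ be the number of sellers with $c_i(O_i)>\kappa$. Since $c(O)\le3\kappa$, we have $r\le2$. Each of their bundles has value at most $u^{(2)}$. Removing these bundles leaves a cheap set $O'$ with
\[
c(O')\le(3-r)\kappa\qquad\text{and}\qquad v(O')\ge\bench-r\,u^{(2)}.
\]
By the choice of $S$ and Lemma~\ref{lem:smooth},
\[
\tv(S)\ge\Gamma(S)\ge\Gamma(O')\ge2^{-(4-r)}\,v(O').
\]
Therefore $\bench\le2^{4-r}\tv(S)+r\,u^{(2)}$. The claim follows because $2^{4-r}+r\le16$ for $r\in\{0,1,2\}$.
\end{proof}

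We can now prove the positive part of Main Theorem~\ref{main:universal}.

\begin{theorem}\label{thm:universal}
The values of $M_1$ and $M_2$ add up to at least $\bench/16$.
\end{theorem}

\begin{proof}
If $\tv(S)\le u^{(2)}$, then $M_1$ alone obtains $\bench/16$, by Lemmas~\ref{lem:second} and~\ref{lem:value}.

Otherwise $\Gamma(S)>0$. For $j\ne i^\star$ we have $c_j(S_j)\le B$, and hence $v(S_j)\le u^{(2)}<\tv(S)$. Lemma~\ref{lem:smooth} then gives $x_j\le v(S_j)/(2\tv(S))<1/2$. By Lemma~\ref{lem:consistent}, $M_2$ buys all of $S$. Its value is at least $v(S)\ge\tv(S)\ge\bench/16$.
\end{proof}

\subsection{The Coin Is Necessary, Even for Additive Valuations}

The following result completes the proof of Main Theorem~\ref{main:universal}.

\begin{theorem}\label{thm:deterministic}
No deterministic, truthful and feasible mechanism approximates $\bench$ within a factor less than $n-1$, even for additive valuations, additive costs, and two items per seller.
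\end{theorem}

\begin{proof}
Suppose that such a mechanism exists. Every seller owns a small item of value $1$ and a big item of value $n^2$. A seller is \emph{ordinary} if these cost $B/n$ and $2B$, respectively. He is \emph{strong} if they cost $0$ and $B$. By feasibility, the big item of an ordinary seller is never bought.

Suppose that an ordinary seller sells his small item at some profile, and that he alone then becomes strong. By reporting his old costs he can secure utility at least $B/n$. So his utility at the new profile is positive. It follows that he receives a positive payment. It also follows that he does not sell his big item, as that would require a payment above $B$.

Start with all sellers ordinary. Then $\bench=n-1$, so some seller $i$ sells his small item. Make $i$ strong. Now no big item is bought, and $\bench\ge n-1$. The mechanism must obtain value greater than $1$, so some seller $j\ne i$ sells his small item.

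Make $j$ strong as well. Then $j$ does not sell his big item, and he receives a positive payment. Less than $B$ remains for $i$, who therefore cannot sell his big item either. The mechanism obtains at most $n$, while $\bench\ge n^2$. This is a contradiction.
\end{proof}

\section{Guarantees Against the First Best}\label{sec:first-best}

In this section we prove Main Theorem~\ref{main:first}. Let $w=\max_{e\in G}v(\{e\})$ and $u=\max_iu_i$. We may assume $w>0$. Since every single item costs at most $B$ and $v$ is subadditive,
\begin{equation}\label{eq:range}
w\le u\le d\,w .
\end{equation}
The mechanisms below are truthful and feasible for all reports. Only their value guarantees use~\eqref{eq:range}.

\begin{theorem}\label{thm:first-upper}
For arbitrary costs, there is a feasible, universally truthful mechanism with expected value at least $\opt/(33+\ln d)$.
\end{theorem}

\begin{proof}
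We first describe a threshold mechanism. Draw $t\in[1,d]$ with an atom of mass $1/(1+\ln d)$ at $1$, and density $1/(t(1+\ln d))$ on $(1,d]$. Approach the sellers in index order, and offer $B$ for any bundle of value at least $tw$. Stop at the first seller who has such a bundle of cost at most $B$, and buy his cheapest one. This is universally truthful and feasible by Observation~\ref{obs:menu}.

A purchase is made whenever $tw\le u$. By~\eqref{eq:range}, the expected value is at least
\[
\frac{w+\int_1^{u/w}w\,dt}{1+\ln d}=\frac u{1+\ln d}.
\]
Run this mechanism with probability $(1+\ln d)/(33+\ln d)$, and run each of $M_1$ and $M_2$ with probability $16/(33+\ln d)$. By Theorem~\ref{thm:universal} and Inequality~\eqref{eq:opt-bench}, the expected value is at least $(u+\bench)/(33+\ln d)\ge\opt/(33+\ln d)$.
\end{proof}

\begin{theorem}\label{thm:first-poly}
For additive costs, there is a feasible mechanism that is truthful in expectation, runs in polynomial time with value and demand queries, and has ratio $O(1+\log d)$ against $\opt$.
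\end{theorem}

\begin{proof}
With probability $1/2$, run the mechanism of Main Theorem~\ref{main:poly}. Otherwise choose $k$ uniformly from $\{0,\dots,\lfloor\log_2d\rfloor\}$ and run $\textsc{Extract}([n],2^kw)$. By~\eqref{eq:range}, one choice of $k$ satisfies $u/2<2^kw\le u\le L([n])$. By Proposition~\ref{prop:extract}, the expected value is at least
\[
\frac12\left(\frac{\bench}{720}+\frac u{90(1+\log_2d)}\right).
\]
Inequality~\eqref{eq:opt-bench} completes the proof.
\end{proof}

Finally, Theorem~\ref{thm:first-upper} is tight up to the additive constant.

\begin{proposition}[See also~\cite{CC14,NPS25}]\label{prop:first-lower}
Every feasible mechanism that is truthful in expectation has ratio at least $\sum_{k=1}^d1/k>\ln d$ against $\opt$. This holds even for one seller, an additive valuation, and additive costs.
\end{proposition}

\begin{proof}
The seller owns $d$ items, and $v(S)=|S|$. In type $k\in\{1,\dots,d\}$ every item costs $\theta_k=B/k$. In type $d+1$ every item costs $\theta_{d+1}=0$. Let $U_k$ be the seller's expected utility in type $k$, so that $U_1\ge0$ and $U_{d+1}\le B$.

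A mechanism with ratio $\rho$ buys at least $k/\rho$ items in expectation from type $k\le d$. Type $k+1$ can imitate type $k$, so $U_{k+1}\ge U_k+(\theta_k-\theta_{k+1})k/\rho$. Summing over $k$ gives
\[
B\ge\frac1\rho\sum_{k=1}^dk(\theta_k-\theta_{k+1})=\frac B\rho\sum_{k=1}^d\frac1k. \qedhere
\]
\end{proof}

\end{document}
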